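\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\hol}{hol}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Improved and Optimal Diameter Bounds\\ for Shortest Closed Geodesics\\ on 2-Spheres and 2-Orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every Riemannian 2-sphere of diameter $D$ has a closed geodesic of length at most $3D$, and at most $\sqrt5\,D$ if its curvature is non-negative. The previous bounds were $4D$ and $3D$. The new bounds hold for all orbifolds homeomorphic to $S^2$ outside an explicit list. We also show that the optimal constant for the class of all compact 2-orbifolds is exactly $4$.
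\end{abstract}

\section{Introduction}

Gromov \cite{Gr83} asked whether the length $\ell(M)$ of the shortest non-trivial closed geodesic of a closed Riemannian manifold is bounded by a dimensional constant times the diameter $D(M)$. For the 2-sphere, Croke \cite{Cr88} obtained the constant $9$ and Maeda \cite{Ma94} lowered it to $5$. Working with 1-cycles, as Calabi and Cao \cite{CC92} had done, Nabutovsky and Rotman \cite{NR02} and independently Sabourau \cite{Sa04} reached $\ell(M)\le4D(M)$. To our knowledge this is still the best general bound. In non-negative curvature, Adelstein and Vargas Pallete \cite{AV22} proved $\ell(M)\le 3D(M)$, with better constants for sufficiently pinched metrics. In the other direction, Balacheff, Croke and Katz \cite{BCK09} found Zoll spheres close to the round one with $\ell(M)>2D(M)$.

Closed geodesics on orbifolds were studied by Guruprasad and Haefliger \cite{GH06}. The quantitative question was taken up by Chen \cite{Ch24}, whose bounds are $\ell(\OO)\le 4D(\OO)$ for compact 2-orbifolds homeomorphic to $S^2$, and $\ell(\OO)\le8D(\OO)$ for those with finite orbifold fundamental group.

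Write $S^2(n_1,\dots,n_k)$ for the sphere with cone points of orders $n_1,\dots,n_k$. We call the following orbifolds \emph{exceptional}:
\[
S^2(2),\qquad S^2(2,n)\ \ (n\ge3\text{ odd}),\qquad S^2(2,3,3),\qquad S^2(2,3,5).
\]

\begin{theorem}\label{thm:three}
Let $\OO$ be a compact Riemannian 2-orbifold homeomorphic to $S^2$ that is not exceptional. Then $\ell(\OO)\le3D(\OO)$. If moreover the curvature is non-negative, then $\ell(\OO)\le\sqrt5\,D(\OO)$. If $\OO$ has at least two cone points, then $\ell(\OO)\le 2D(\OO)$, whatever the curvature.
\end{theorem}

\begin{corollary}
Every Riemannian 2-sphere $M$ satisfies $\ell(M)\le3D(M)$. In non-negative curvature, $\ell(M)\le\sqrt5\,D(M)$.
\end{corollary}

Some exception in Theorem \ref{thm:three} is necessary. The next result replaces Chen's constant $8$ by $4$, with no assumption on the topology, and shows that no smaller constant works even for orbifolds homeomorphic to $S^2$.

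\begin{theorem}\label{thm:four}
Every compact Riemannian 2-orbifold satisfies $\ell(\OO)\le4D(\OO)$. The constant is optimal: $S^2(2,3,5)$ carries metrics with $\ell/D$ arbitrarily close to $4$.
\end{theorem}

We do not determine the optimal constant for smooth spheres, which now lies in $(2,3]$, and in $(2,\sqrt5]$ for non-negative curvature. Nor do we determine it for the exceptional orbifolds other than $S^2(2,3,5)$.

The idea behind Theorem \ref{thm:three} is as follows. In the absence of short closed geodesics, every short loop has a preferred filling. Hence, of the two discs bounded by two minimizing geodesics with common endpoints, one is distinguished; we call it small. Fixing one endpoint and varying the other, one finds three minimizing geodesics that cut the sphere into three small discs, and these give a closed geodesic of length at most $4D$. This much is a version of the known arguments \cite{NR02,Sa04}; see in particular Rotman's proof in \cite[Section 2]{AV22}. We let both endpoints vary. A cup product on $S^2\times S^2$ then forces a configuration of \emph{five} minimizing geodesics in which any two adjacent discs have a small union. It is the cup product that Farber \cite{Fa03} used to compute the topological complexity of $S^2$; for its relation to minimizing geodesics, compare \cite{RM20}. From the five geodesics, a constrained minimization leads to the bound $3D$.

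Section \ref{sec:prelim} fixes conventions. In Section \ref{sec:filling} we construct the fillings and show that they are additive when there is no cone point of order two. Such points are a real obstruction, and we do not rely on the deformation theorems for orbifold 1-cycles in \cite{Ch24}. In Section \ref{sec:pentagon} we find the five geodesics, and in Section \ref{sec:use} we derive length bounds from them. Section \ref{sec:proof} completes the proofs of the upper bounds. Section \ref{sec:sharp} constructs the metrics on $S^2(2,3,5)$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Orbifolds and Geodesics}

Orbifolds are compact and connected, with no boundary other than mirrors. A geodesic is a path that is a geodesic in the orbifold charts. We denote the underlying length space by $M=|\OO|$, the length of a path $c$ by $|c|$, and its reverse by $\bar c$. Until Section \ref{sec:proof}, $M$ is an oriented sphere. The singular points are then finitely many cone points. A cone point $x$ of order $n$ has local group $\Gamma_x=\Z/n$ and total angle $2\pi/n\le\pi$. We use two elementary facts.

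\begin{itemize}
\item[(G1)] Consider a surface with such cone points whose boundary, if any, is piecewise geodesic with interior angles at most $\pi$. A locally shortest curve in it is a geodesic. Apart from its endpoints, it avoids the interior cone points and the corners of angle less than $\pi$.
\item[(G2)] A geodesic that reaches a cone point of even order retraces itself, because the local group contains the half-turn. So a geodesic of length $\lambda>0$ between two such points, distinct or not, extends to a closed geodesic of length $2\lambda$.
\end{itemize}

\subsection{Orbifold Loops}

We use the orbifold paths and loops of \cite[Section 2]{GH06}: finite sequences of paths in charts, joined by changes of charts, up to subdivision and change of representatives. Based loops are based at a point of a chart. The constant loops based over $x$ are the elements of $\Gamma_x$. A \emph{wedge} is a pair $(c_1,c_2)$ of loops based at the same point of a chart, so that $c_1c_2$ is defined. Its length is $|c_1|+|c_2|$.

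All paths are Lipschitz. Convergence means uniform convergence of the pieces and convergence of the changes of charts, with a common Lipschitz bound. Continuity always refers to this convergence. By the Arzel\`a--Ascoli theorem, the loops or wedges with a given Lipschitz bound form a compact space, on which length is lower semicontinuous. Minimizing sequences will be parametrized with constant speed.

\subsection{Circle Bundles}

Fix a smooth 2-form $\omega$ supported in the regular part of $M$, with $\int_M\omega=1$. Let $H\to M$ be a principal $\R/\Z$-bundle with a connection whose holonomy is
\[
\hol(c)=\int_\Sigma\omega \mod \Z\qquad(\partial\Sigma=c).
\]
Its Euler class $\xi$ generates $H^2(M;\Z)$. Parallel transport depends continuously on the path. The following criterion will be used to trivialize bundles built from $H$.

\begin{lem}\label{lem:trivial}
Let $\pi:Y\to B$ be a proper continuous surjection of metric spaces, $E\to B$ a principal $\R/\Z$-bundle, and $s:Y\to E$ a continuous map over $B$. Suppose that a continuous function $\phi:Y\times_BY\to\R$ satisfies
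\[
\phi(y,y')\equiv s(y)-s(y')\mod\Z,\qquad \phi(y,y')+\phi(y',y'')=\phi(y,y'').
\]
Then $E$ is trivial.
\end{lem}

\begin{proof}
Fix $b\in B$ and $y_0\in\pi^{-1}(b)$. Trivialize $E$ near $b$, so that $s$ becomes $\R/\Z$-valued with $s(y_0)=0$. Then $\phi(\cdot,y_0)$ is a real lift of $s$ on $\pi^{-1}(b)$. Extend it by Tietze's theorem. Near the fibre the extension is close to $s$ modulo $\Z$, so it can be corrected to a lift $h$ of $s$. The function $h(y)-h(y')-\phi(y,y')$ is continuous, integer-valued, and zero over $b$. By properness, it is defined and zero over a neighbourhood of $b$.

A partition of unity on $B$ now gives a continuous $h:Y\to\R$ with $h(y)-h(y')=\phi(y,y')$ on all of $Y\times_BY$. So $s-h$ is constant on the fibres of the quotient map $\pi$, and descends to a section of $E$.
\end{proof}

\section{Fillings of Short Loops}\label{sec:filling}

Throughout Sections \ref{sec:filling}--\ref{sec:use} we fix a number $L$ with $0<L<\ell(\OO)$.

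\subsection{The Filling Function}

\begin{lem}\label{lem:F}
There is a unique continuous real function $F$ on the orbifold loops of length at most $L$ that lifts $\hol$ and vanishes on constant loops.
\end{lem}

\begin{proof}
Let $\Lambda$ be the compact space of such loops with a fixed Lipschitz bound, and let $N$ be large and even. The Birkhoff process $\Psi:\Lambda\to\Lambda$ replaces the arcs over the intervals $[2i/N,(2i+2)/N]$ by geodesic segments in convex charts, and then does the same for the intervals shifted by $1/N$. It is continuous and does not increase length. Replacing only an initial part of each arc gives a homotopy in $\Lambda$ from the identity to $\Psi$ that fixes constant loops.

As on a manifold, $\Psi$ strictly decreases the energy of every loop that is neither constant nor a closed geodesic. Since $L<\ell(\OO)$, it follows that $|\Psi^kc|\to0$. The convergence is uniform in $c$ by Dini's theorem. On very short loops $\hol$ is close to $0$, and so has a continuous lift close to $0$. Homotopy lifting gives $F$ on $\Lambda$.

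The difference of two such lifts is locally constant, $\Psi$-invariant, and zero on constant loops. Hence it vanishes. In particular, $F$ does not depend on the Lipschitz bound.
\end{proof}

By uniqueness, $F(\bar c)=-F(c)$. Also, $F$ is unchanged by reparametrizing, by moving the basepoint along the loop, and by cancelling a backtrack $\tau\bar\tau$. Indeed, these operations are realized by homotopies that preserve $\hol$ and do not increase length.

\subsection{Additivity}

The \emph{defect} of a wedge of length at most $L$ is $F(c_1c_2)-F(c_1)-F(c_2)$. It is an integer, hence locally constant, and it is symmetric in $c_1,c_2$. The first case in the next proof is the figure-eight argument of \cite{CC92,NR02,Sa04}.

\begin{thm}\label{thm:add}
If $\OO$ has no cone point of order two, then every wedge of length at most $L$ has defect zero.
\end{thm}

\begin{proof}
Otherwise choose a shortest wedge $(c_1,c_2)$ with non-zero defect, based over $x$. No nearby wedge is shorter, so each $c_i$ is constant or a geodesic loop. They are not both constant.

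Suppose that neither is constant. Varying the basepoint in its chart shows that the four unit tangent vectors pointing away from it sum to zero. Four unit vectors in a plane with sum zero form two opposite pairs. Hence one of $c_1$, $c_1c_2$, $c_1\bar c_2$ is a closed geodesic, contrary to $L<\ell(\OO)$.

Now suppose that $c_2\in\Gamma_x$ is constant. Then $F$ takes at least two values on the loops $c_1h$, $h\in\Gamma_x$. So $x$ is a cone point, of order $n\ge3$. Put $\theta=2\pi/n$. In the chart, each loop $c_1h$ has an oriented angle between its two tangent vectors pointing away from the basepoint. None of these angles is $\pi$, as none of the loops is a closed geodesic. We can therefore list the loops as $c^1,\dots,c^n$, with angles
\[
-\pi<\beta_1<\dots<\beta_n<\pi,\qquad\beta_{j+1}-\beta_j=\theta .
\]
Choose $j$ with $F(c^j)\ne F(c^{j+1})$. As $n\ge3$, some $k\in\{j,j+1\}$ differs from $1$ and $n$, and then $|\beta_k|<\pi-\theta$. The other of the two loops is $c^kr$, with $r$ a rotation by $\pm\theta$. Thus $(c^k,r)$ is again a shortest wedge with non-zero defect.

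Move its basepoint a distance $t$ along the bisector of the angle $\beta_k$, to a point $y$ of the chart. The first loop gets shorter by $2t\cos(\beta_k/2)+o(t)$. The constant loop $r$ becomes the segment from $y$ to its rotated image, of length $2t\sin(\theta/2)+o(t)$. Since $\cos(\beta_k/2)>\sin(\theta/2)$, the wedge gets shorter, a contradiction.
\end{proof}

\emph{From here to the end of Section \ref{sec:use}, $\OO$ has no cone point of order two.}

\begin{cor}\label{cor:add}
The function $F$ descends to a continuous function on the loops in $M$ of length at most $L$. If two such loops have a common basepoint and $|c_1|+|c_2|\le L$, then $F(c_1c_2)=F(c_1)+F(c_2)$.
\end{cor}

\begin{proof}
A loop in $M$ lifts to an orbifold loop: lift each excursion from the cone points separately. If there are finitely many excursions, two lifts differ by the insertion of finitely many constant loops. By Theorem \ref{thm:add}, this does not change $F$. In general, replace all but finitely many of the short excursions by constant paths and pass to the limit. The descended function is continuous because lifts of a convergent sequence subconverge. Additivity is Theorem \ref{thm:add}.
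\end{proof}

\begin{lem}\label{lem:twocones}
If $x_1\ne x_2$ are cone points, then $L<2d(x_1,x_2)$.
\end{lem}

\begin{proof}
Suppose not. Cut $M$ along a minimizing geodesic $\gamma$ from $x_1$ to $x_2$. This gives a disc $\Omega$ with two corners, of angles less than $\pi$. To a loop $c$ in $\Omega$ with $|c|\le L$ assign the locally constant integer $F(c)-\int_\Sigma\omega$, where $\Sigma$ is a 2-chain in $\Omega$ bounded by $c$. It is $0$ for constant loops. It is $-1$ for $\partial\Omega$, since $F(\gamma\bar\gamma)=0$. By (G1), a shortest loop for which it is non-zero is a closed geodesic. This contradicts $L<\ell(\OO)$.
\end{proof}

\subsection{Small Polygons}

For a loop $c$ in $M$ with $|c|\le L$, choose a Lipschitz 2-chain $\Sigma$ with $\partial\Sigma=c$ and $\int_\Sigma\omega=F(c)$. Two choices differ by a boundary, so the degree $W_c(y)$ of $\Sigma$ at a point $y\notin c$ is well defined. This winding number is locally constant in $(c,y)$, and additive in the sense of Corollary \ref{cor:add}.

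A \emph{polygon} is a closed disc $X\subset M$ bounded by a simple piecewise geodesic loop that meets cone points only at its vertices. The closure $X'$ of $M\setminus X$ is also a polygon. A polygon is \emph{convex} if its interior angles are at most $\pi$.

\begin{defn}
A polygon $X$ is \emph{small} if $W_c=0$ on $M\setminus X$ for every loop $c$ in $X$ with $|c|\le L$.
\end{defn}

\begin{lem}\label{lem:small}
A polygon contained in a small polygon is small. If $|\partial X|\le L$, then exactly one of $X$ and $X'$ is small, and
\begin{equation}\label{eq:FX}
F(\partial X)=\int_X\omega\ \text{ if $X$ is small},\qquad F(\partial X)=\int_X\omega-1\ \text{ if $X'$ is small}.
\end{equation}
\end{lem}

\begin{proof}
For a loop $c$ in $X$, the function $W_c$ is constant on the connected set $M\setminus X$. This gives the first statement. Both formulas in \eqref{eq:FX} follow from the definition, and they show that $X$ and $X'$ are not both small.

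Let $X$ be any polygon that is not small, and let $c$ be a shortest loop in $X$ with $W_c\ne0$ outside $X$. It is non-constant and locally shortest in $X$. It is also simple: otherwise it would split into two shorter loops, one of which would have non-zero winding number outside $X$, by additivity. Hence $c$ avoids the cone points and is a geodesic, except possibly at vertices of $X$. At such a vertex the angle of $c$, measured inside $X$, is at least $\pi$.

If $X$ were convex, $c$ would be a closed geodesic. So convex polygons are small. In general, the angle condition says that the polygon bounded by $c$ that contains $X'$ is convex. It is therefore small, and so is $X'$.
\end{proof}

\section{Five Minimizing Geodesics}\label{sec:pentagon}

In this section and the next we assume in addition that $L\ge2D(\OO)$.

\subsection{Essential Triples and Pentagons}

Let $G(p,q)$ be the set of minimizing geodesics $[0,1]\to M$ from $p$ to $q$. Distinct members meet only at $p$ and $q$, so $G(p,q)$ is cyclically ordered. For distinct $\gamma,\gamma'\in G(p,q)$, let $[\gamma,\gamma']$ be the digon with oriented boundary $\gamma\bar\gamma'$. Write $\gamma\to\gamma'$ if this digon is small. By Lemma \ref{lem:small}, exactly one of $\gamma\to\gamma'$ and $\gamma'\to\gamma$ holds, and
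\begin{equation}\label{eq:mono}
\gamma\to\gamma'\ \text{ and }\ [\alpha,\beta]\subset[\gamma,\gamma']\quad\Longrightarrow\quad\alpha\to\beta .
\end{equation}
For arbitrary members of $G(p,q)$, put
\[
f(\gamma,\gamma')=F(\gamma\bar\gamma'),\qquad
\delta(\gamma_0,\gamma_1,\gamma_2)=f(\gamma_0,\gamma_1)+f(\gamma_1,\gamma_2)+f(\gamma_2,\gamma_0).
\]
Both functions are alternating, and they are continuous as $p$ and $q$ vary. Call a triple \emph{essential} if $\gamma_0\to\gamma_1\to\gamma_2\to\gamma_0$. By \eqref{eq:mono}, an essential triple is in cyclic order. Also by \eqref{eq:mono}, at least two of the three digons into which three distinct geodesics cut $M$ are small. So \eqref{eq:FX} shows that $\delta=1$ on essential triples, $\delta=-1$ on their reverses, and $\delta=0$ on all other triples.

\begin{defn}
A \emph{pentagon} is a cyclically ordered family of five distinct geodesics $\gamma_i\in G(p,q)$, $i\in\Z/5$, with $\gamma_i\to\gamma_{i+2}$ for all $i$.
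\end{defn}

The next lemma is a case of the known structure of locally transitive tournaments.

\begin{lem}\label{lem:classes}
Suppose that $G(p,q)$ contains an essential triple but no pentagon. Then it has a partition into sets $G_i$, $i\in\Z/3$, such that the essential triples are exactly the elements of $G_0\times G_1\times G_2$ and their cyclic permutations.
\end{lem}

\begin{proof}
Fix an essential triple $(\gamma_0,\gamma_1,\gamma_2)$ and let $G_i=\{\gamma:\gamma_{i-1}\to\gamma\to\gamma_{i+1}\}$. These sets are disjoint, and $\gamma_i\in G_i$. A geodesic $\gamma$ strictly between $\gamma_i$ and $\gamma_{i+1}$ satisfies $\gamma_i\to\gamma\to\gamma_{i+1}$. It lies in $G_i$ if $\gamma_{i-1}\to\gamma$, and in $G_{i+1}$ otherwise. So we have a partition. By cyclic symmetry, it suffices to show that $\to$ is a linear order on $G_0$, and that $\alpha\to\beta$ for all $\alpha\in G_0$ and $\beta\in G_1$.

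Cut the cyclic order at $\gamma_2$ to get a linear order $<$. If $\alpha<\alpha'$ in $G_0$, then $[\alpha,\alpha']\subset[\gamma_2,\alpha']$, so $\alpha\to\alpha'$. This proves the first claim.

By \eqref{eq:mono}, every member of $G_0$ precedes every member of $G_1$. Suppose that $\beta\to\alpha$ with $\alpha\in G_0$ and $\beta\in G_1$. Then $[\alpha,\beta]$ lies in neither of the small digons $[\gamma_0,\beta]$ and $[\alpha,\gamma_1]$. Hence $\alpha<\gamma_0<\gamma_1<\beta$. But now $(\gamma_2,\alpha,\gamma_0,\gamma_1,\beta)$ is a pentagon.
\end{proof}

\subsection{Existence of a Pentagon}

\begin{thm}\label{thm:pentagon}
For some $p,q\in M$, the set $G(p,q)$ contains a pentagon.
\end{thm}

\begin{proof}
Let $E\to M\times M$ be the principal $\R/\Z$-bundle whose fibre over $(p,q)$ consists of the equivariant maps $H_p\to H_q$. Its Euler class is $e=1\times\xi-\xi\times1$, so
\begin{equation}\label{eq:cup}
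e^2=-2\,\xi\times\xi\ne0\quad\text{in } H^4(M\times M;\Z)\cong\Z .
\end{equation}
Parallel transport along $\gamma\in G(p,q)$ is an element $s(\gamma)\in E_{(p,q)}$, and $s(\gamma)-s(\gamma')\equiv f(\gamma,\gamma')$ modulo $\Z$.

The space of all minimizing geodesics is compact. Since $\delta$ is continuous, so is the space of essential triples. The image $Z\subset M\times M$ of the latter is therefore closed. Over its complement $U$ we have $\delta=0$, so $E|_U$ is trivial by Lemma \ref{lem:trivial}.

Suppose that there is no pentagon. For essential triples $T=(\gamma_i)$ and $T'=(\gamma'_j)$ with the same endpoints, define
\[
S(T)=3\sum_i s(\gamma_i)\in E^{\otimes9},\qquad \phi(T,T')=\sum_{i,j}f(\gamma_i,\gamma'_j).
\]
Then $\phi$ is continuous and alternating, and $\phi(T,T')\equiv S(T)-S(T')$. For a third such triple $T''=(\gamma''_k)$,
\[
3\big(\phi(T,T')+\phi(T',T'')+\phi(T'',T)\big)=\sum_{i,j,k}\delta(\gamma_i,\gamma'_j,\gamma''_k).
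\]
By Lemma \ref{lem:classes}, each of the three triples has one member in each class. So three terms on the right equal $1$, three equal $-1$, and the rest vanish. Lemma \ref{lem:trivial} now gives a section of $E^{\otimes9}$ over $Z$, which extends to an open set $V\supset Z$.

Thus $e$ vanishes on $U$ and $9e$ vanishes on $V$. These open sets cover $M\times M$, so the cup product $9e^2$ is zero. This contradicts \eqref{eq:cup}.
\end{proof}

\section{Length Bounds from a Pentagon}\label{sec:use}

Fix a pentagon $(\gamma_i)$ in $G(p,q)$ and put $d=d(p,q)$. By \eqref{eq:mono}, we also have $\gamma_i\to\gamma_{i+1}$ for all $i$.

\subsection{Arbitrary Curvature}

\begin{thm}\label{thm:3d}
We have $L<3d$.
\end{thm}

\begin{proof}
Suppose that $L\ge3d$. Among any three of the five digons $[\gamma_{i-1},\gamma_{i+1}]$, two have disjoint interiors. So at most two of the five have an angle greater than $\pi$ at $p$, and at most two have such an angle at $q$. After relabelling, $X=[\gamma_{-1},\gamma_1]$ is convex. The geodesic $\gamma_0$ divides $X$ into $A_-=[\gamma_{-1},\gamma_0]$ and $A_+=[\gamma_0,\gamma_1]$, whose angles are less than $\pi$.

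A \emph{configuration} consists of a possibly constant subsegment $\tau$ of $\gamma_0$, running from $u$ to $v$ in the direction of $\gamma_0$, and two paths $\sigma_\pm$ in $A_\pm$ from $u$ to $v$. Writing $a_\pm=|\sigma_\pm|$ and $b=|\tau|$, we require
\begin{equation}\label{eq:constraints}
a_++a_-\le2d,\qquad a_+-b\le d,\qquad a_--b\le d .
\end{equation}
Let $P_\pm$ be the path obtained from $\gamma_0$ by substituting $\sigma_\pm$ for $\tau$, and set
\[
\Delta_\pm=F(P_\pm\bar\gamma_{\mp2})-F(\sigma_\pm\bar\tau)-F(\gamma_0\bar\gamma_{\mp2}).
\]
The first loop has length $2d+a_\pm-b\le3d$. Since $\tau$ is minimizing, the second has length $a_\pm+b\le a_++a_-\le2d$. So $\Delta_\pm$ is defined, and it is a locally constant integer.

For $\tau=\gamma_0$ and $\sigma_\pm=\gamma_{\pm1}$, the pentagon relations give
\[
\Delta_+=\delta(\gamma_{-2},\gamma_0,\gamma_1)=1,\qquad \Delta_-=-\delta(\gamma_{-1},\gamma_0,\gamma_2)=-1 .
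\]
The conditions \eqref{eq:constraints} are closed. Hence, among the configurations with both $\Delta_+\ne0$ and $\Delta_-\ne0$, there is one that minimizes $a_++a_-$. Fix it.

We claim that $a_\pm+b>d$ for both signs. The loops $\sigma_\pm\bar\tau$ and $\gamma_0\bar\gamma_{\mp2}$ both pass through $u$. Their product at $u$ becomes $P_\pm\bar\gamma_{\mp2}$ when $\bar\tau\tau$ is cancelled. If $a_\pm+b\le d$, their total length is at most $3d\le L$, and Corollary \ref{cor:add} gives $\Delta_\pm=0$. This proves the claim. Consequently,
\[
a_\mp-b\le 2d-(a_\pm+b)<d,\qquad 2b>2d-a_+-a_-\ge0 .
\]
So the last two inequalities in \eqref{eq:constraints} are strict, and $u\ne v$. It follows that no small variation of $u,v$ along $\gamma_0$ and of $\sigma_\pm$ in $A_\pm$ decreases $a_++a_-$. By (G1), $\sigma_\pm$ are geodesics with no cone point in their interiors.

Let $\alpha_\pm\in[0,\pi]$ be the angle at $u$ between $\tau$ and $\sigma_\pm$, measured in $A_\pm$. Move $u$ towards $q$ by a signed distance $t$, and join it to nearby points of $\sigma_\pm$ by segments. These segments lie in $A_\pm$ by convexity. The change in $a_++a_-$ is
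\[
-(\cos\alpha_++\cos\alpha_-)\,t+o(t).
\]
Taking $t>0$ gives $\alpha_++\alpha_-\ge\pi$. If $u\ne p$, taking $t<0$ gives the opposite inequality. If $u=p$, the opposite inequality holds because $X$ is convex. In both cases $\alpha_++\alpha_-=\pi$. In particular $u$ is regular, since cone angles are at most $2\pi/3$.

As $\sigma_+$ and $\sigma_-$ leave $\gamma_0$ on opposite sides, the loop $\sigma_+\bar\sigma_-$ is smooth at $u$. The same argument applies at $v$. So this loop is a non-trivial closed geodesic of length at most $2d$, a contradiction.
\end{proof}

\subsection{Non-negative Curvature}

We need a length estimate of a type that goes back to Aleksandrov and Strel'tsov, and we include a proof.

\begin{lem}\label{lem:digon}
Let $B$ be a digon of non-negative curvature with no interior cone point. Let $\gamma,\sigma$ be its geodesic sides, and suppose that its angles $\alpha,\beta$ are acute. Then $|\sigma|\cos\frac{\alpha+\beta}2\le|\gamma|$.
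\end{lem}

\begin{proof}
Parametrize both sides by arc length, starting at the vertex of angle $\alpha$. For $0<t<|\sigma|$, choose a shortest segment in $B$ from $\sigma(t)$ to $\gamma$, with length $h(t)$ and foot $\gamma(x(t))$. As the angles are acute, it meets $\gamma$ orthogonally at an interior point. The segments for different $t$ are disjoint, so $x$ is increasing.

The segment cuts $B$ into two triangles. Write $\frac\pi2-\psi(t)$ for the angle at $\sigma(t)$ of the triangle containing $\sigma(0)$. The Gauss--Bonnet formula for the two triangles gives $-\beta\le\psi\le\alpha$. Let $\nu$ be the inward unit normal of $\gamma$. Differentiating $\sigma(t)=\exp(h(t)\nu(x(t)))$ gives, almost everywhere,
\[
h'=\sin\psi,\qquad Jx'=\cos\psi .
\]
Here $J$ is the value at $h(t)$ of the solution of $J''+KJ=0$ along the segment with $J(0)=1$ and $J'(0)=0$. There is no earlier focal point and $K\ge0$, so $0\le J\le1$. Therefore $\int\sin\psi=0$ and $\int\cos\psi\le|\gamma|$. With $\psi_0=(\alpha-\beta)/2$ we obtain
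\[
|\sigma|\cos\frac{\alpha+\beta}2\le\int\cos(\psi-\psi_0)=\cos\psi_0\int\cos\psi\le|\gamma| .\qedhere
\]
\end{proof}

\begin{thm}\label{thm:sqrt5}
If $\OO$ has non-negative curvature, then $L\le\sqrt5\,d$.
\end{thm}

\begin{proof}
The ten angles of the digons $[\gamma_i,\gamma_{i+1}]$ add up to at most $4\pi$. So we may assume that $A=[\gamma_0,\gamma_1]$ has angle sum at most $4\pi/5$. By Gauss--Bonnet, this sum is the total curvature of $A$, including the contributions of interior cone points. It is less than $\pi$, so $A$ contains no interior cone point and no simple geodesic loop.

Hence a geodesic from $p$ to $q$ in $A$, other than the two sides, is simple and cuts $A$ into two digons. One of them has angle sum at most $2\pi/5$. By Lemma \ref{lem:digon}, every geodesic from $p$ to $q$ in $A$ has length at most
\[
d/\cos(\pi/5)=(\sqrt5-1)d .
\]

Suppose that $L>\sqrt5\,d$. Take a homotopy $P_t$ in $A$ from $\gamma_0$ to $\gamma_1$ with fixed endpoints. Apply the Birkhoff process with fixed endpoints in the convex disc $A$. It fixes $\gamma_0$ and $\gamma_1$, and under iteration the length of each $P_t$ decreases to that of a geodesic. By compactness of the parameter interval, after finitely many steps $|P_t|<L-d$ for all $t$.

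The loops $\gamma_{-2}\bar P_t$ then have length less than $L$, and they avoid the interior of $[\gamma_1,\gamma_3]$. Their winding number there is independent of $t$. But it is $0$ for $t=0$, because $\gamma_{-2}\to\gamma_0$, and $-1$ for $t=1$, because $\gamma_1\to\gamma_3=\gamma_{-2}$. This is a contradiction.
\end{proof}

\section{Proof of the Upper Bounds}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
Write $\ell=\ell(\OO)$ and $D=D(\OO)$. First suppose that there is no cone point of order two. If $\ell>3D$, then Theorems \ref{thm:pentagon} and \ref{thm:3d} with $L=3D$ give a contradiction. If the curvature is non-negative and $\ell>\sqrt5\,D$, then Theorems \ref{thm:pentagon} and \ref{thm:sqrt5} with $\sqrt5\,D<L<\ell$ give a contradiction. If there are at least two cone points, Lemma \ref{lem:twocones} gives $\ell\le2D$.

Now suppose that there is a cone point $o$ of order two. We show that $\ell\le2D$. If there is a second point of even order, this follows from (G2). Otherwise there are at least three cone points, since $\OO$ is not exceptional. Note that a loop of infinite order in $\pi_1^{\mathrm{orb}}(\OO)$ has length at least $\ell$, because a shortest loop in its free homotopy class is a non-trivial closed geodesic.

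If there are at least four cone points, join two of them by a minimizing geodesic and take the boundary of a thin neighbourhood of it. This loop has at least two cone points on each side. So it has infinite order in the orbifold fundamental groups of both sides, and hence in their amalgamated product $\pi_1^{\mathrm{orb}}(\OO)$. Letting the neighbourhood shrink gives $\ell\le2D$.

It remains to treat $S^2(2,m,n)$ with $3\le m\le n$ odd, where $n\ge7$ or $m=n=5$. A minimizing geodesic from $o$ to the point of order $n$ determines generators $s,r$ of the two local groups with
\[
\pi_1^{\mathrm{orb}}(\OO)=\langle s,r\mid s^2=r^n=(sr)^m=1\rangle .
\]
Each $sr^k$ is represented by a loop that runs along this geodesic and back, of length at most $2D$. Realize the group as a hyperbolic triangle group in $\mathrm{PSL}_2(\R)$, with the centres of $s$ and $r$ at distance $\rho$. Then $|\operatorname{tr}(sr^k)|=2\cosh\rho\,\sin(k\pi/n)$ for $0<k<n$, and this equals $2\cos(\pi/m)$ for $k=1$. For $k=(n-1)/2$ we get
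\[
|\operatorname{tr}(sr^k)|=\frac{\cos(\pi/m)}{\sin(\pi/2n)}>2 .
\]
So this element has infinite order.
\end{proof}

For the upper bound in Theorem \ref{thm:four}, put $R(p)=\max_qd(p,q)$. For smooth spheres, the next lemma is due to Rotman; see \cite[Section 1]{AV22}.

\begin{lem}\label{lem:radius}
Let $\OO$ be homeomorphic to $S^2$ and let $p\in M$. If $p$ is a cone point of even order, or if $\OO$ has no cone point of order two, then $\ell(\OO)\le4R(p)$.
\end{lem}

\begin{proof}
Suppose that $L=4R(p)<\ell(\OO)$, and let $F$ be given by Lemma \ref{lem:F}. We claim that every wedge based over $p$ with $|c_1|,|c_2|\le2R(p)$ has defect zero. In the second case this is Theorem \ref{thm:add}. In the first case, a shortest counterexample contains a non-constant geodesic loop at $p$, and (G2) gives $\ell(\OO)\le L$.

For $\gamma,\gamma'\in G(p,q)$, choose lifts $c,c'$ to orbifold paths between fixed chart points over $p$ and $q$. The claim gives
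\begin{equation}\label{eq:cocycle}
F(c\bar c')+F(c'\bar c'')=F(c\bar c'')
\end{equation}
for any three such lifts. The other lifts of $\gamma$ are the paths $gch$ with $g\in\Gamma_p$ and $h\in\Gamma_q$. By the claim, $F(gch\bar c)=F(ch\bar c)$, and $h\mapsto F(ch\bar c)$ is a homomorphism from the finite group $\Gamma_q$ to $\R$. It therefore vanishes.

By \eqref{eq:cocycle}, the number $f(\gamma,\gamma')=F(c\bar c')$ is thus independent of the lifts. It is continuous, because lifts of a convergent sequence subconverge. Apply Lemma \ref{lem:trivial} to $f$ and to the parallel transport of a fixed point of $H_p$ along the minimizing geodesics from $p$. It shows that $H$ is trivial, which is false.
\end{proof}

\begin{proof}[Proof of the inequality in Theorem \ref{thm:four}]
Here $M$ is any compact surface, possibly with mirror boundary. If $M$ is not simply connected, a shortest non-contractible loop in $M$ has length at most $2D(\OO)$. It is a closed geodesic by (G1).

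If $M$ is a sphere, apply Lemma \ref{lem:radius}, with $p$ of even order if such a point exists.

If $M$ is a disc, let $\hat\OO$ be the orientation double cover. It is homeomorphic to $S^2$ and consists of two copies of $M$ glued along the boundary. Closed geodesics of $\hat\OO$ project to closed geodesics of $\OO$ of the same length. In $\hat\OO$, every point $p$ of the gluing curve has $R(p)\le D(\OO)$. So Lemma \ref{lem:radius} gives the bound, unless $\hat\OO$ has a cone point of even order off that curve. Such a point is at distance at most $2D(\OO)$ from its mirror image, and then (G2) gives the bound.
\end{proof}

\section{Optimality of the Constant 4}\label{sec:sharp}

Let $\OO_0$ be the quotient of the unit sphere by the group $V$ of order four generated by the half-turns about the coordinate axes. It is the double of an octant. Since $\sum_{g\in V}\langle y,gy'\rangle=0$ for all unit vectors $y,y'$, we have $D(\OO_0)\le\pi/2$. A generic geodesic of $\OO_0$ closes up only after length $2\pi$. As in \cite{BCK09}, we perturb a metric all of whose geodesics are closed. Here the perturbation changes the orders of two cone points, and it removes the closed geodesics of length close to $\pi$.

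\subsection{The Metrics}

For small $\epsilon>0$ put $\alpha=\frac34\epsilon$ and $\beta=2\epsilon$. Consider the spherical triangle with vertices
\[
o=(0,0,1),\qquad x=(\cos\alpha,0,\sin\alpha),\qquad z=(0,\cos\beta,\sin\beta).
\]
It has a right angle at $o$. Its angles $A_x,A_z$ at the other two vertices satisfy
\begin{equation}\label{eq:angles}
A_x=\tfrac\pi2-\beta+O(\epsilon^2),\qquad A_z=\tfrac\pi2-\alpha+O(\epsilon^2),
\end{equation}
and $\langle x,z\rangle=O(\epsilon^2)$. Take the double of this triangle, and let $\iota$ be the reflection that exchanges the two copies. Around $y\in\{x,z\}$ use polar coordinates $r\le\pi/5$, $\theta\in\R/2A_y\Z$, with the sides of the triangle at $\theta\in A_y\Z$. In these coordinates $\iota$ is $\theta\mapsto-\theta$.

Set $n_x=5$ and $n_z=3$. Replace the metric around $y$ by
\[
k_y(r)^2\,dr^2+\sin^2r\,d\theta^2,
\]
where $k_y$ is smooth and non-increasing, equals $n_yA_y/\pi$ for $\sin r\le\epsilon-\epsilon^2$, and equals $1$ for $\sin r\ge\epsilon$. Near $y$ this is the quotient of a round cap by $\Z/n_y$. We obtain a Riemannian orbifold $\OO_\epsilon$ of type $S^2(2,3,5)$. As $\epsilon\to0$, it converges smoothly to $\OO_0$ away from $x$ and $z$. Since $1\le k_y\le5/2$, also $D(\OO_\epsilon)\to D(\OO_0)$. The following result therefore completes the proof of Theorem \ref{thm:four}.

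\begin{thm}\label{thm:example}
We have $\liminf_{\epsilon\to0}\ell(\OO_\epsilon)\ge2\pi$.
\end{thm}

\subsection{Geodesics near the Vertices}

Along a unit speed geodesic in the ball $r\le\pi/5$ around $y$, the Clairaut constant $\dot\theta\sin^2r$ is preserved. Let $u$ be its absolute value. The radius decreases to $\arcsin u$ and then increases until the geodesic leaves the ball. In terms of $\rho=\sin r$,
\[
\Big|\frac{dt}{d\rho}\Big|=\frac{k_y\,\rho}{\sqrt{\rho^2-u^2}\sqrt{1-\rho^2}},\qquad
\Big|\frac{d\theta}{d\rho}\Big|=\frac{k_y\,u}{\rho\sqrt{\rho^2-u^2}\sqrt{1-\rho^2}} .
\]
By comparison with the round sphere, a passage through the ball of radius $r_0$ takes time at most $5r_0$.

Call the value $\theta_*$ of $\theta$ at the point closest to $y$ the \emph{axis} of the passage. Compare it with the axis of the great circle along which the geodesic arrives. For $u\ge\epsilon$ they agree, and we set $g_y(u)=0$. For $0<u<\epsilon$ the axis is advanced, in the direction of turning, by
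\[
g_y(u)=\int_u^\epsilon\frac{(k_y-1)\,u\,d\rho}{\rho\sqrt{\rho^2-u^2}\sqrt{1-\rho^2}}\ \ge0 .
\]
For a geodesic through the cone point, $\theta$ changes by $n_yA_y$. We regard it as turning in either direction, with $g_y(0)=(n_yA_y-\pi)/2$. The function $\arccos(u/\rho)$ is a primitive of $u/(\rho\sqrt{\rho^2-u^2})$. Hence, uniformly in $u\ge0$,
\begin{equation}\label{eq:g}
g_y(u)=\Big(\frac{n_y}2-1\Big)\arccos\big(\min\{1,u/\epsilon\}\big)+o(1)\qquad(\epsilon\to0).
\end{equation}
The reflection $\theta\mapsto2\theta_*-\theta$ exchanges the incoming and outgoing branches of a passage. Therefore
\begin{equation}\label{eq:axis}
\text{if $\iota$ exchanges the two branches, then }\theta_*\in A_y\Z .
\end{equation}

\subsection{Exclusion of Short Closed Geodesics}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Suppose that, along a sequence $\epsilon\to0$, there are non-trivial closed geodesics $c_\epsilon$ in $\OO_\epsilon$ whose lengths tend to $\lambda<2\pi$. Every passage near $x$ or $z$ extends out to $r=\pi/5$ at both ends. So $\lambda>0$, and the number of passages is bounded. As a passage spends time at most $5r_0$ within distance $r_0$ of its vertex, a subsequence converges to a closed curve $c$ in $\OO_0$ of length $\lambda$. It visits $\{x,z\}$ finitely often and is a geodesic elsewhere.

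A closed geodesic of $\OO_0$ shorter than $2\pi$ comes from a great circle on which a non-trivial element of $V$ acts as a rotation. This is a coordinate circle, and its image meets $\{x,z\}$. So $c$ does visit $\{x,z\}$. Between consecutive visits it follows either the side $xz$, of length $\pi/2$, or a loop of length $\pi$. The side $xz$ is used an even number of times. Hence $\lambda=\pi$, and there are two cases.

\medskip
\emph{Case 1: $c$ is a loop at one of $x,z$ that misses the other.} Suppose first that it is based at $x$. Write $y^*$ for the image of $y$ under the half-turn about $o$. The quadrilateral $xzx^*z^*$ is an orbifold chart for the complement of the side $xz$. Outside a small fixed ball around $x$, the geodesic $c_\epsilon$ lifts to an arc of a great circle in this quadrilateral, joining a point near $x^*$ to a point near $x$.

Let $N$ be the oriented unit normal of the plane of this circle. The Clairaut constants at the two ends are $\langle N,x^*\rangle$ and $\langle N,x\rangle$. They belong to the same passage, so they agree. Hence $N\perp(1,0,0)$, and $\iota$ exchanges the two branches at $x$. After applying the half-turn if necessary, we have
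\[
\pm N=(0,\cos\varphi_\epsilon,-\sin\varphi_\epsilon),\qquad 0\le\varphi_\epsilon\to\varphi<\pi/2 ,
\]
where the last inequality holds because $c$ misses $z$. Thus $u=\sin\alpha\sin\varphi_\epsilon$.

Measure $\theta$ from the side $xo$ towards the side $xz$. The great circle arrives at $\theta=\varphi+o(1)$, turns in the positive direction, and has axis $\varphi+\frac\pi2+o(1)$. In the limit, \eqref{eq:g} and \eqref{eq:axis} give
\[
\varphi+\tfrac32\arccos\big(\tfrac34\sin\varphi\big)\in\tfrac\pi2\Z .
\]
Since $\varphi/3\le\arcsin(\frac34\sin\varphi)\le\varphi$, the left side is within $\varphi/2<\pi/4$ of $3\pi/4$. This is impossible.

If the loop is based at $z$, the same argument gives
\[
\varphi+\tfrac12\arccos\big(\min\{1,2\sin\varphi\}\big)\in\tfrac\pi2\Z .
\]
The left side is positive and at most $\varphi+\frac12(\frac\pi2-\varphi)<\frac\pi2$, so this is impossible too.

\medskip
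\emph{Case 2: $c$ runs along the side $xz$ and back.} Unfold the two triangles along this side onto the unit sphere. Outside small fixed balls around $x$ and $z$, the geodesic $c_\epsilon$ consists of two arcs of great circles. They are close to the side and run in opposite directions. So their oriented unit normals $N,N'$ are close to the two opposite unit normals of the plane spanned by $x$ and $z$. The Clairaut constants give
\[
\langle N,x\rangle=\langle N',x\rangle,\qquad\langle N,z\rangle=\langle N',z\rangle .
\]
Hence $N'$ is the mirror image of $N$ in that plane, and $\iota$ exchanges the two arcs.

Put $u=|\langle N,x\rangle|$ and $v=|\langle N,z\rangle|$; both tend to $0$. Let $\kappa=\pm1$ be the sign of $\langle N,x\rangle\langle N,z\rangle$, chosen arbitrarily if this product vanishes. The direction from $x$ to the nearest point of the first great circle is that of the tangential part of $-\operatorname{sign}\langle N,x\rangle\,N$. The unit tangent of the side at $x$ is $z+O(\epsilon^2)$. So the axis of the great circle at $x$, measured from the side in the direction of turning, is
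\[
\tfrac\pi2+\kappa v(1+o(1))+O(\epsilon^2).
\]
The same holds at $z$, with $u$ in place of $v$. By \eqref{eq:axis} there are integers $i,j$ with
\begin{align}
\tfrac\pi2+g_x(u)+\kappa v(1+o(1))+O(\epsilon^2)&=iA_x,\label{eq:x}\\
\tfrac\pi2+g_z(v)+\kappa u(1+o(1))+O(\epsilon^2)&=jA_z.\label{eq:z}
\end{align}
By \eqref{eq:g} we have $0\le g_z\le\frac\pi4+o(1)$, so $j=1$. Then \eqref{eq:angles} and \eqref{eq:z} force $\kappa=-1$ and
\begin{equation}\label{eq:u}
u=(1+o(1))\big(\tfrac34\epsilon+g_z(v)\big).
\end{equation}
In particular $g_x(u)\le\frac32\arccos\frac34+o(1)$. As $\frac32\arccos\frac34<\frac\pi2$, we get $i=1$. Now \eqref{eq:angles} and \eqref{eq:x} give
\begin{equation}\label{eq:v}
v=(1+o(1))\big(2\epsilon+g_x(u)\big).
\end{equation}
So $v>\epsilon$ for small $\epsilon$, and $g_z(v)=0$. By \eqref{eq:u}, $u/\epsilon\to\frac34$, and therefore $g_x(u)\to\frac32\arccos\frac34>0$. By \eqref{eq:v}, this contradicts $v\to0$.
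\end{proof}

\end{document}
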